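# A Closed Subgroup Theorem For Diffeomorphism Groups Of Finite Regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diffeomorphisms of class $C^k$ or $H^s$ of a closed $n$-manifold form a Banach manifold, and subgroups are usually shown to be submanifolds by the implicit function theorem. The main examples are the volume-preserving and symplectic groups of Sobolev class. However, this method depends on elliptic estimates. It gives no answer in the classes $C^k$, for the group of all $H^s$ contact diffeomorphisms, or for a subgroup which is not defined by a differential equation. We prove that every closed subgroup of $\mathrm{Diff}^1$ with a transitive Lie algebra meets $\mathrm{Diff}^k$ in a smooth Banach submanifold for all $k\ge2$, with similar statements in Sobolev and Hölder classes. The chart is an infinite coarse-to-fine composition of flows and loses no derivative. The volume-preserving, symplectic and contact groups of class $C^k$ are submanifolds if and only if $k\ge 2$, and the $H^s$ contact group is a Hilbert submanifold for every $s>n/2+1$.

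**Contents**

1. Introduction
2. Closed subgroups of finite regularity
3. A multiscale exponential chart
4. Intermezzo: The class $C^1$
5. The closed subgroup theorem
6. Automorphism groups and right-invariant metrics
7. Conclusion

Appendix A. Proof of the product formula

## 1. Introduction

Since the work of Ebin and Marsden [12], much of the analysis on diffeomorphism groups has been carried out on their completions of finite regularity. These are half-Lie groups [3, 18]: topological groups and Banach manifolds with smooth right translations. To use this calculus under a geometric constraint, one must know that the constrained group is a submanifold. In finite dimension Cartan's closed subgroup theorem settles the matter, but that theorem fails even in Hilbert space [23]. The available substitutes are the implicit function and Frobenius theorems of [12, 24], which rely on Hodge theory and leave basic cases undecided.

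Elliptic estimates fail in the classes $C^k$; see [8, 20] for the divergence and Jacobian equations. Conservative $C^k$ maps can be approximated by smooth ones [2, 28], but to our knowledge it has remained open whether they form a submanifold. For contact diffeomorphisms, Omori [24] obtains a Hilbert manifold by requiring an extra derivative on the conformal factor, and Bland and Duchamp [5] by passing to Folland–Stein spaces. The group of all $H^s$ contact diffeomorphisms has been regarded as failing to be a submanifold [13, §2.3].

In this paper we prove a closed subgroup theorem which needs no defining equation. We smooth vector fields by averaging over flows of the subgroup itself (Section 2). Composing the flows of the resulting dyadic pieces, with the finest scales applied first, gives a smooth chart in finite regularity (Section 3). Some regularity beyond $C^1$ is necessary, since the classical groups of class $C^1$ are not submanifolds (Section 4). We then show that the chart linearizes every closed subgroup of $\mathrm{Diff}^l$ with a transitive Lie algebra, in the $C^k$, Hölder and Sobolev classes contained in $C^{l+1}$ (Section 5). This gives the exact range of $k$ for the classical groups, and the submanifold and Hopf–Rinow properties for the $H^s$ contact group (Section 6).

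## 2. Closed subgroups of finite regularity

### 2.1. Admissible function spaces

Let $M$ be a closed connected smooth $n$-manifold, with an embedding $\iota:M\to\mathbb R^D$. Self-maps of $M$ and vector fields are regarded as $\mathbb R^D$-valued functions. Let $\Pi(x)$ be the orthogonal projection onto $T_xM$, and let $\nabla f$ be the list of derivatives of $f$ along $\Pi e_1,\dots,\Pi e_D$. The derivative of $f$ along a vector field $u$ is then $u\cdot\nabla f$, and $u\cdot\nabla\iota=u$. We write $e$ for the identity, $\exp(u)$ for the time-one map of $u$, and $g^*u=(dg)^{-1}u\circ g$.

The norms of $C^m$ and $C^{m,\alpha}$, $0<\alpha<1$, are $\|\cdot\|_m$ and $\|\cdot\|_{m,\alpha}$. The closure of $C^\infty$ in $C^{m,\alpha}$ is $c^{m,\alpha}$. For a function space $E$ we set $\|f\|_{E,m}=\sum_{j\le m}\|\nabla^jf\|_E$. We denote by $\mathfrak X^E$ and $\mathrm{Diff}^E$ the vector fields and the $C^1$ diffeomorphisms with components in $E$, and abbreviate the superscript $C^k$ to $k$.

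**Definition 2.1** (Admissible space). *The admissible spaces are $C^k$ for integers $k\ge2$, $c^{k,\alpha}$ for integers $k\ge1$, and $H^s$ for real $s>n/2+1$.*

We use the following classical properties of an admissible space $E$ (see [7, 10, 12, 15, 26]).

**(E.1)** Smooth functions are dense in $E$, and $C^L\subset E\subset C^{1,\delta}$ continuously for some integer $L$ and some $\delta\in(0,1)$.

**(E.2)** $\|fh\|_E\le C(\|f\|_E\|h\|_0+\|f\|_0\|h\|_E)$.

**(E.3)** $\mathrm{Diff}^E$ is a topological group and a smooth submanifold of $E^D$. Its tangent space at $g$ consists of the $z\in E^D$ with $z(x)\in T_{g(x)}M$. Composition $E\times\mathrm{Diff}^E\to E$ is continuous, so right translations are restrictions of bounded linear maps.

**(E.4)** Superposition with a smooth function is a smooth operation on tuples of functions in $E$. This also holds for $c^{0,\alpha}$.

A subset of a Banach manifold is a *$C^j$ submanifold* if, near each of its points, some $C^j$ chart of the ambient manifold takes it onto an open subset of a closed linear subspace. We do not require this subspace to be complemented.

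### 2.2. The Lie algebra of a closed subgroup

Let $l\ge1$ be an integer and let $G$ be a closed subgroup of $\mathrm{Diff}^l$.

**Definition 2.2.** *The Lie algebra of $G$ is*
$$\mathfrak g=\{X\in\mathfrak X^\infty:\ \exp(tX)\in G\text{ for all }t\}.$$
*It is transitive if its values span $T_xM$ at every $x$. We write $\bar{\mathfrak g}$ for its uniform closure, and set $\mathfrak g^E=\bar{\mathfrak g}\cap\mathfrak X^E$ and $G^E=G\cap\mathrm{Diff}^E$.*

The next statement is a form of the classical product formula [9]. A proof is included in Appendix A.

**Proposition 2.3** (Product formula). *Let $h_\nu\in\mathrm{Diff}^l$ and $\epsilon_\nu\to0^+$ satisfy $(h_\nu-\iota)/\epsilon_\nu\to w$ in $C^l$. Then $w$ is a vector field, and $h_\nu^{\lfloor t/\epsilon_\nu\rfloor}\to\exp(tw)$ in $C^l$ for each $t\ge0$.*

**Proposition 2.4.** *The set $\mathfrak l$ of $C^l$ vector fields whose flow lies in $G$ is a closed linear subspace of $\mathfrak X^l$. It is invariant under $g^*$ for $g\in G^{l+1}$. In particular, $\mathfrak g=\mathfrak l\cap\mathfrak X^\infty$ is a closed linear subspace of $\mathfrak X^\infty$.*

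*Proof.* For $w\in\mathfrak X^l$ we have
$$\frac{\exp(\epsilon w)-\iota}{\epsilon}=\frac1\epsilon\int_0^\epsilon w\circ\exp(sw)\,ds\longrightarrow w\quad\text{in }C^l.$$
Hence $(\exp(\epsilon v)\circ\exp(\epsilon w)-\iota)/\epsilon\to v+w$, and Proposition 2.3 shows that $\mathfrak l$ is stable under sums. If $w_\nu\in\mathfrak l$ tends to $w$, apply the same proposition to $\exp(\epsilon_\nu w_\nu)$, with $\epsilon_\nu\to0$ fast enough. Finally, the flow of $g^*w$ is $g^{-1}\circ\exp(tw)\circ g$. ∎

For closed groups of smooth diffeomorphisms, see [4, Appendix B].

### 2.3. Smoothing along a transitive family

Let $X_1,\dots,X_\kappa$ be smooth vector fields spanning every tangent space, and put $\gamma_a=\exp(\sum a_iX_i)$ for $a\in\mathbb R^\kappa$. On a small ball around $0$, the map $a\mapsto\gamma_a(x)$ is a submersion for every $x$. Choose an even smooth function $\rho$ of integral one, compactly supported in this ball. For $0<\epsilon\le1$ define
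$$A_\epsilon u=\int\rho(a)\,\gamma_{\epsilon a}^*u\,da,\qquad B^i_\epsilon u=\int a_i\rho(a)\,\gamma_{\epsilon a}^*u\,da,\qquad K_i=\int_0^1B^i_\epsilon\,d\epsilon .$$
This kind of averaging goes back to Gårding [14] and de Rham [11]. In this subsection, $\mathcal E$ is either admissible or one of $C^k$, $c^{k,\alpha}$ with $k\ge0$.

**Proposition 2.5.** *For all $k,m\ge0$ and $\alpha\in(0,1)$:*

1. *$\|A_\epsilon u\|_{\mathcal E,m}\le C\epsilon^{-m}\|u\|_{\mathcal E}$, and $A_\epsilon u\to u$ in $\mathcal E$ for $u\in\mathfrak X^{\mathcal E}$.*
2. *$\|A_{\epsilon}u-A_{\epsilon/2}u\|_m\le C\epsilon^{1+\alpha-m}\|u\|_{1,\alpha}$.*
3. *$K_i$ is bounded from $C^{k,\alpha}$ to $C^{k+1,\alpha}$, and every $u\in\mathfrak X^1$ satisfies*
$$u=A_1u-\sum_iK_i[X_i,u].\tag{1}$$

*Proof.* Both $A_\epsilon$ and $B^i_\epsilon$ have the form
$$O^\phi_\epsilon f(x)=\int\phi(x,a,\epsilon)f(\gamma_{\epsilon a}(x))\,da,$$
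where the matrix $\phi$ is smooth up to $\epsilon=0$ and vanishes for $a\notin\operatorname{supp}\rho$. Such operators are bounded on $\mathcal E$ uniformly in $\epsilon$.

Let $Y$ be a smooth vector field. By the submersion property there is a smooth $c(x,b)\in\mathbb R^\kappa$ with $Y(f\circ\gamma_b)(x)=c(x,b)\cdot\partial_b[f(\gamma_b(x))]$. Integration by parts in $a$ gives
$$Y\,O^\phi_\epsilon=\epsilon^{-1}O^{\phi'}_\epsilon,\qquad \phi'=\epsilon\,Y\phi-\operatorname{div}_a\big(\phi\,c(x,\epsilon a)\big).\tag{2}$$
Iterating (2) proves the bound in the first point. Convergence holds for smooth $u$, and then for all $u$ by density.

Call $\phi$ *balanced* if $\int\phi\,da=O(\epsilon)$ uniformly in $x$. In that case, subtracting $f(x)$ under the integral gives $\|O^\phi_\epsilon f\|_0\le C\epsilon^\alpha\|f\|_{0,\alpha}$. The kernel $\phi'$ in (2) is always balanced. So is the kernel of $B^i_\epsilon$, because $\rho$ is even. Therefore
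$$\|B^i_\epsilon f\|_{k+m}\le C\epsilon^{\alpha-m}\|f\|_{k,\alpha}\tag{3}$$
for $k=0$ and $m\ge0$. The bound also holds for $k,m\ge1$: put the first $k$ derivatives on $f$ and $\phi$ by the chain rule, and use (2) for the others.

Differentiation along the flow gives $\partial_\epsilon A_\epsilon u=\sum_iB^i_\epsilon[X_i,u]$. Integrating over $[\epsilon/2,\epsilon]$ proves the second point, and integrating over $(0,1]$ proves (1). Finally, (3) with $m=1,2$ bounds $\|K_if\|_{k+1}$, and bounds the increment of $\nabla^{k+1}K_if$ between points at distance $d$ by
$$C\|f\|_{k,\alpha}\int_0^1\min(\epsilon^{\alpha-1},d\,\epsilon^{\alpha-2})\,d\epsilon\le C'd^\alpha\|f\|_{k,\alpha}.\qquad∎$$

When $\mathfrak g$ is transitive, we always choose the $X_i$ in $\mathfrak g$.

**Proposition 2.6.** *Suppose that $\mathfrak g$ is transitive.*

1. *$A_\epsilon\bar{\mathfrak g}\subset\mathfrak g$ and $K_i\mathfrak g\subset\mathfrak g$.*
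2. *$\mathfrak g^{\mathcal E}$ is the closure of $\mathfrak g$ in $\mathfrak X^{\mathcal E}$.*
3. *$\mathfrak l\subset\bar{\mathfrak g}$. In particular $g^*X\in\bar{\mathfrak g}$ for $g\in G^{l+1}$ and $X\in\mathfrak g$.*

*Proof.* Each $\gamma_a$ is a smooth element of $G$. By Proposition 2.4, the smoothing operators $A_\epsilon$ and $B^i_\epsilon$ therefore map $\mathfrak l$ into $\mathfrak g$. The operator $A_\epsilon$ is continuous from $\mathfrak X^0$ to $\mathfrak X^\infty$, and the integral defining $K_iX$ converges in $C^\infty$ for smooth $X$. This proves the first point. The other two follow from $A_\epsilon u\to u$. ∎

## 3. A multiscale exponential chart

### 3.1. Definition of the chart

This section uses only the spanning family $(X_i)$. Put $S_0=0$ and $S_j=A_{2^{-j}}$ for $j\ge1$, and define $S_t$ for real $t\ge0$ by affine interpolation. For a vector field $u$, set
$$u_t=(S_{j+1}-S_j)u\quad(j\le t<j+1),\qquad r_t(u)=u-S_tu .$$
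Then $u_t$ is smooth and $\partial_tr_t(u)=-u_t$. Let $E$ be admissible, with $\delta$ as in (E.1). Proposition 2.5 gives, for every $m\ge0$:

**(S.1)** $\|u_t\|_m\le C2^{(m-1-\delta)t}\|u\|_{1,\delta}$ and $\|r_t(u)\|_0\le C2^{-(1+\delta)t}\|u\|_{1,\delta}$.

**(S.2)** $\|u_t\|_{E,m}\le C2^{mt}\|u\|_E$ and $\|r_t(u)\|_E\le C\|u\|_E$. Moreover $r_t(u)\to0$ in $E$.

**Definition 3.1** (Multiscale exponential). *For an integer $T\ge0$ we set*
$$\Psi_T(u)=\lim_{j\to\infty}\exp(u_T)\circ\exp(u_{T+1})\circ\dots\circ\exp(u_j),\qquad\Psi=\Psi_0 .$$

**Theorem 3.2** (Smoothness of the chart). *For $u\in\mathfrak X^E$ the limit exists in $\mathrm{Diff}^E$. The map $\Psi_T:\mathfrak X^E\to\mathrm{Diff}^E$ is smooth, with $\Psi(0)=e$ and $d\Psi(0)=\mathrm{Id}$. Moreover*
$$\Psi_T(u)=\iota+u-S_Tu+\mathcal R_T(u),\tag{4}$$
*where, for $\|u\|_{1,\delta}\le R$,*
$$\begin{aligned}\|\mathcal R_T(u)\|_E&\le C2^{-\delta T}(1+\|u\|_E),\\ \|d\mathcal R_T(u)v\|_E&\le C2^{-\delta T}\big(\|v\|_E+\|u\|_E\|v\|_{1,\delta}\big).\end{aligned}\tag{5}$$
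*The constant depends on $R$, $E$ and $\delta$, but not on $T$.*

**Remark 3.3.** The order of the factors matters. The field $u_j$ is evaluated at points which the finer flows have moved by $O(2^{-(1+\delta)j})$, much less than its wavelength. Using a smoothing parameter as the time of an evolution goes back to Nash [22], and the summation by parts below is modelled on Bony's paraproduct [6]. Infinite compositions indexed by scale, with factors obtained by minimization, appear in the work of Modin, Nachman and Rondi [21].

### 3.2. Transport estimates and smoothness

For $t\ge T$, let $F_t(u):M\to\mathbb R^D$ solve
$$\partial_tF_t=u_t\cdot\nabla F_t,\qquad F_T=\iota .$$
Thus $F_t=\exp(u_T)\circ\dots\circ\exp(u_{j-1})\circ\exp((t-j)u_j)$ for $j=\lfloor t\rfloor$. By smooth dependence of flows on parameters, $u\mapsto F_t(u)$ is smooth with values in every $C^m$.

Fix $v^1,\dots,v^q\in\mathfrak X^E$. For $I\subset\{1,\dots,q\}$, let $F^I_t$ be the mixed derivative of $F_t$ at $u$ in the directions $(v^i)_{i\in I}$. Then
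$$\partial_tF^I_t=u_t\cdot\nabla F^I_t+\sum_{i\in I}v^i_t\cdot\nabla F_t^{I\setminus\{i\}},\qquad F^I_T=0\ \text{ if }I\ne\emptyset.\tag{6}$$
Assume that $u$ and the $v^i$ have $C^{1,\delta}$ norm at most $R$, where $R\ge1$, and put
$$\Lambda=1+\|u\|_E+\sum_i\|v^i\|_E .$$
Constants below may depend on $R,E,\delta,m,q$, but not on $T$, $t$ or $\Lambda$.

**Lemma 3.4.** *For all $I$ and $m\ge0$,*
$$\|\nabla F^I_t\|_m\le C2^{mt},\qquad\|\partial_tF^I_t\|_m\le C2^{(m-1-\delta)t}.$$

*Proof.* We prove the first bound by induction on $|I|$ and, for fixed $I$, on $m$. Let $y(t)=\|\nabla F^I_t\|_m$. Apply $\nabla^j$ to (6), for $1\le j\le m+1$. Leibniz's rule gives
$$\|[\nabla^j,u_t\cdot\nabla]f\|_0\le C\sum_{p=0}^m\|u_t\|_{p+1}\|\nabla f\|_{m-p}.$$
For $f=F^I_t$, the term $p=0$ is at most $C2^{-\delta t}y(t)$ by (S.1). By induction the other terms are at most $C2^{(m-\delta)t}$, and so are the source terms $\|v^i_t\cdot\nabla F_t^{I\setminus\{i\}}\|_{m+1}$. Transport preserves the uniform norm, so
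$$y(t)\le C+C\int_T^t2^{-\delta s}\big(y(s)+2^{ms}\big)\,ds .$$
Since $2^{-\delta s}$ is integrable, Gronwall's lemma gives $y(t)\le C2^{mt}$. The second bound follows from (6) and (S.1). ∎

**Lemma 3.5.** *For all $I$ and $m\ge0$,*
$$\|\nabla F^I_t\|_{E,m}\le C\Lambda2^{(m+1)t},\qquad\|\partial_tF^I_t\|_{E,m}\le C\Lambda2^{mt}.$$

*Proof.* For $a\ge1$, let $H(a)$ be the assertion that $\|\nabla F^I_t\|_{E,m}\le C\Lambda2^{(m+a)t}$ for all $I$ and $m$. By (E.1) and Lemma 3.4, $H(L)$ holds.

Assume $H(a)$ and put $a'=\max(1,a-\delta)$. By (E.2), (S.1), (S.2) and Lemma 3.4,
$$\begin{aligned}\|u_t\cdot\nabla F^I_t\|_{E,m}&\le C\sum_{p\le m}\Big(\|u_t\|_{E,p}\|\nabla F^I_t\|_{m-p}+\|u_t\|_p\|\nabla F^I_t\|_{E,m-p}\Big)\\&\le C\Lambda\big(2^{mt}+2^{(m+a-1-\delta)t}\big).\end{aligned}$$
The other terms of (6) obey the same bound. Hence
$$\|\partial_tF^I_t\|_{E,m}\le C\Lambda2^{(m+a'-1)t}\quad\text{for all }m.$$
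Integrating this bound with $m+1$ in place of $m$ gives $H(a')$. After finitely many steps $a'=1$, which proves both claims. ∎

*Proof of Theorem 3.2.* Put $\widetilde F_t=F_t+r_t(u)\cdot\nabla F_t$. This is a smooth function of $u\in\mathfrak X^E$ with values in $E^D$. Since $\partial_tr_t(u)=-u_t$, the transport term cancels:
$$\partial_t\widetilde F_t=r_t(u)\cdot\nabla\partial_tF_t,\qquad\widetilde F_T=\iota+u-S_Tu .\tag{7}$$
Every mixed derivative in $u$ of $\partial_t\widetilde F_t$ is a sum of terms $r_t(w)\cdot\nabla\partial_tF^I_t$, where $w$ is $u$ or one of the $v^i$. By (E.2) and the two lemmas, the norm in $E$ of such a term is at most
$$C\|r_t(w)\|_E\|\partial_tF^I_t\|_1+C\|r_t(w)\|_0\|\partial_tF^I_t\|_{E,1}\le C\Lambda2^{-\delta t}.$$
Thus $\widetilde F_t$ and all its Fréchet derivatives converge as $t\to\infty$, uniformly on bounded subsets of $\mathfrak X^E$. The limit is smooth. Integration from $T$ to $\infty$ gives (4) and (5) for this limit; for the second bound in (5), normalize $\|v\|_{1,\delta}=1$. Moreover
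$$\|\widetilde F_t-F_t\|_E\le C\|r_t(u)\|_E+C\Lambda2^{-\delta t}\longrightarrow0,$$
so the limit is $\Psi_T(u)$.

The inverses of the $F_t$ have Lipschitz constant at most $\exp(C\sum_j\|u_j\|_1)$. Hence $\Psi_T(u)$ is an injective $C^1$ immersion of $M$ in itself, and so a diffeomorphism. Finally, both factors in $r_t(u)\cdot\nabla\partial_tF_t$ vanish at $u=0$. Therefore $\mathcal R_0(0)=0$ and $d\mathcal R_0(0)=0$. ∎

### 3.3. Change of regularity

By the inverse function theorem, $\Psi$ is a diffeomorphism near $0$ in each admissible class. Its domain need not shrink when the regularity increases.

**Proposition 3.6.** *Let $E\subset E_0$ be admissible. Suppose that $\Psi$ maps an open set $U\subset\mathfrak X^{E_0}$ diffeomorphically onto an open subset of $\mathrm{Diff}^{E_0}$. Then it maps $U\cap\mathfrak X^E$ diffeomorphically onto $\Psi(U)\cap\mathrm{Diff}^E$.*

*Proof.* Use the same $\delta$ for both spaces. Let $u\in U$ with $\Psi(u)\in\mathrm{Diff}^E$. We have
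$$\Psi_T(u)=\big(\exp(u_0)\circ\dots\circ\exp(u_{T-1})\big)^{-1}\circ\Psi(u),\tag{8}$$
so $\Psi_T(u)$ is of class $E$. By (4), $b=u+\Pi\mathcal R_T(u)$ belongs to $\mathfrak X^E$.

The map $\Phi(w)=b-\Pi\mathcal R_T(w)$ fixes $u$. By (5), for large $T$ it contracts the ball $\|w-u\|_{E_0}\le1$ by a factor $\frac12$, and for $w,w'$ of class $E$ in this ball,
$$\|\Phi(w)\|_E\le\|b\|_E+\tfrac12(1+\|w\|_E),$$
$$\|\Phi(w)-\Phi(w')\|_E\le\tfrac12\|w-w'\|_E+(\|w\|_E+\|w'\|_E)\|w-w'\|_{E_0}.$$
Iterate $\Phi$ from a smooth point of the ball. The iterates converge geometrically to $u$ in $E_0$ and are bounded in $E$. The norms $\sigma_j$ in $E$ of their successive differences satisfy $\sigma_{j+1}\le\frac12\sigma_j+C2^{-j}$, so they are summable. Hence $u\in\mathfrak X^E$, and $\Psi$ is a smooth bijection between the two sets in the statement.

It remains to show that $d\Psi(u)$ is onto in the class $E$. Suppose that $v\in\mathfrak X^{E_0}$ and that $d\Psi(u)v$ is of class $E$. Differentiating (8) shows that $d\Psi_T(u)v$ is of class $E$, and then so is $(\mathrm{Id}+\Pi\,d\mathcal R_T(u))v$. For large $T$, this operator is invertible on both $\mathfrak X^E$ and $\mathfrak X^{E_0}$ by (5). Thus $v\in\mathfrak X^E$. ∎

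## 4. Intermezzo: The class $C^1$

The previous section used the exponent $\delta>0$ throughout. Before turning to general subgroups, we show that the classical groups are not submanifolds when this gain is absent.

**Theorem 4.1.** *Let $n\ge2$, and let $G$ be the group of $C^1$ diffeomorphisms preserving a smooth volume form, symplectic form or contact structure. Then $G$ is not a $C^1$ submanifold of $\mathrm{Diff}^1$.*

**Remark 4.2.** We show that the tangent spaces of $G$ cannot vary continuously. The obstruction is related to those of [8, 20]. Riesz products were used to prove non-inequalities of this kind in [16], and the limit in Step 3 is the multiscale convergence of [1].

*Proof.* **Step 1: two shears.** Choose coordinates in which the structure is given by
$$dx_1\wedge\dots\wedge dx_n,\qquad \omega=dx_1\wedge dx_2+\cdots,\qquad\text{or}\qquad\vartheta=dx_3+x_1dx_2+x_4dx_5+\cdots.$$
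In this proof, $\partial_i$ and $e_i$ refer to these coordinates. For a function $H$, let $Y_H$ be, respectively, the field $\partial_2H\,e_1-\partial_1H\,e_2$, the field with $i_{Y_H}\omega=dH$, or the contact field with $\vartheta(Y_H)=-H$. Fix a ball $B$ and a cutoff $\chi$, supported in the chart and equal to $1$ near $\bar B$.

Let $N\ge1$ and $\epsilon=N^{-1/2}$. On the torus $\mathbb T^{2N}$ with its normalized measure, define
$$P=\operatorname{Im}\prod_{m=1}^N(1+\mathrm i\epsilon\cos\theta_{2m}),\qquad Q=\operatorname{Re}\prod_{m=1}^N(1+\mathrm i\epsilon\cos\theta_{2m-1}).$$
All partial products have modulus at most $(1+1/N)^{N/2}<2$. The means of $P$ and $Q$ are $0$ and $1$. For a function $\Phi$ on the torus, write
$$\Phi^\lambda(x)=\Phi(\lambda x_1,\lambda^2x_2,\lambda^3x_1,\dots,\lambda^{2N}x_2).$$

Integrating term by term, choose $a(x_2)$ and $b(x_1)$ with $a''=P^\lambda$ and $b''=-Q^\lambda$, such that $a\to0$ and $b\to-x_1^2/2$ in $C^1$ as $\lambda\to\infty$. Put $u=Y_{\chi a}$ and $v=Y_{\chi b}$. Their flows lie in $G$. For $\lambda$ large in terms of $N$, their $C^1$ norms are bounded independently of $N$.

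Let $g=\exp(tu)$ with $0<t\le1$, so that $\|g-\iota\|_1\le Ct$. For large $\lambda$ we have on $B$
$$g(x)=x+ta'(x_2)e_1,$$
with the extra term $-ta(x_2)e_3$ in the contact case. On $B$, the field $v$ depends only on $x_1$, with $v_1=0$ and $\partial_1v_2=Q^\lambda$.

**Step 2: the linearized constraint.** Suppose that $G$ is a $C^1$ submanifold. Let $\Gamma$ be a local $C^1$ parametrization of $G$ with $\Gamma(0)=e$. For small $t$ we can write $g=\Gamma(y)$ and set
$$w=d\Gamma(y)\,d\Gamma(0)^{-1}v\in T_gG.$$
By continuity of $d\Gamma$, we can fix $t>0$, *independently of $N$ and $\lambda$*, such that $z=w-v$ satisfies
$$|\partial_iz_j|\le\eta:=\tfrac18\quad\text{on }B.$$

An element $h\in G$ near $g$ satisfies on $B$, respectively,
$$\det dh=1,\qquad\omega(\partial_1h,\partial_2h)=1,\qquad d\vartheta(\partial_1h,\partial_2h-x_1\partial_3h)=\vartheta_{h(x)}(\partial_3h).$$
To obtain the last identity, write $h^*\vartheta=f\vartheta$ with $f$ continuous. In distributions, $\vartheta\wedge h^*d\vartheta=\vartheta\wedge d(f\vartheta)=f\,\vartheta\wedge d\vartheta$. Now evaluate on $(e_3,e_1,e_2-x_1e_3)$.

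Differentiate these identities at $g$ in the direction $w$. In all three cases we get on $B$
$$\partial_1z_1+\partial_2z_2-tP^\lambda(Q^\lambda+\partial_1z_2)=\sum_{i\ge3}\sum_jc_{ij}\,\partial_iz_j .\tag{9}$$
The right side is, respectively, $-\sum_{i\ge3}\partial_iz_i$, zero, or $x_1\partial_3z_2+\vartheta_{g(x)}(\partial_3z)$. In particular, the $c_{ij}$ converge uniformly to smooth functions as $\lambda\to\infty$.

**Step 3: separation of scales.** Fix $N$, and a nonnegative $\beta\in C_c^\infty(B)$ of integral one. We have $\int\beta\,\Phi^\lambda dx\to\int\Phi\,d\theta$ for trigonometric polynomials $\Phi$, and hence for continuous $\Phi$. Thus
$$\limsup_{\lambda\to\infty}\Big|\int\beta\,\partial_iz_j\,\Phi^\lambda dx\Big|\le\eta\|\Phi\|_{L^1}.$$
Along a subsequence, these integrals therefore converge to $\int Z_{ij}\Phi\,d\theta$ for all continuous $\Phi$, where $\|Z_{ij}\|_\infty\le\eta$.

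Call $k\in\mathbb Z^{2N}\setminus\{0\}$ of *type 1* or *type 2* according as its last nonzero entry has odd or even index. If $k$ has type $d$, then $(e^{\mathrm ik\cdot\theta})^\lambda=e^{\mathrm i\xi\cdot x}$, where $|\xi_d|\to\infty$ and $\xi_i/\xi_d\to0$ for $i\ne d$. For $\psi\in C_c^\infty(B)$, apply the identity $\int\partial_iz_j\,\partial_d\varphi=\int\partial_dz_j\,\partial_i\varphi$ to $\varphi=\psi e^{\mathrm i\xi\cdot x}/(\mathrm i\xi_d)$. It gives
$$\int\psi\,\partial_iz_j\,e^{\mathrm i\xi\cdot x}dx\longrightarrow0\qquad(i\ne d).$$
Consequently, the nonzero Fourier modes of $Z_{1j}$ have type 1, those of $Z_{2j}$ have type 2, and the right side of (9) contributes only a constant to the limit. Hence
$$Z_{11}+Z_{22}=tPW+\text{constant},\qquad W=Q+Z_{12}.\tag{10}$$

**Step 4: the contradiction.** Let $\mathbb E_j$ denote averaging over $\theta_{j+1},\dots,\theta_{2N}$. The nonzero modes of $P$ have type 2 and those of $W$ have type 1, so their last entries cannot cancel in a product. It follows that $\mathbb E_j(PW)=\mathbb E_jP\;\mathbb E_jW$. Also $\mathbb E_{2m}W=\mathbb E_{2m-1}W$. Applying $\sum_m(\mathbb E_{2m}-\mathbb E_{2m-1})$ to (10) gives
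$$Z_{22}-\mathbb E_0Z_{22}=t\sum_{m=1}^ND_m\,\mathbb E_{2m-1}W,$$
where
$$D_m=(\mathbb E_{2m}-\mathbb E_{2m-1})P=\epsilon\cos\theta_{2m}\operatorname{Re}\prod_{r<m}(1+\mathrm i\epsilon\cos\theta_{2r}).$$
Since $|D_m|\le2\epsilon$, we obtain
$$\Big|t\sum_mD_m\,\mathbb E_{2m-1}Q\Big|\le2\eta+2t\epsilon N\eta\tag{11}$$
almost everywhere, and then everywhere by continuity.

Evaluate at $\theta=0$ and put $\zeta=1+\mathrm i\epsilon$. The sum in (11) becomes $\epsilon$ times
$$\sum_{m=1}^N\operatorname{Re}\zeta^{m-1}\operatorname{Re}\zeta^m=\frac12\sum_{m=1}^N|\zeta|^{2m-2}+\frac12\operatorname{Re}\frac{\zeta(\zeta^{2N}-1)}{\zeta^2-1}\ge\frac N2-\frac2\epsilon .$$
Here we used $|\zeta|\le2$, $|\zeta^{2N}|\le3$ and $|\zeta^2-1|\ge2\epsilon$. Thus (11) yields $t(\sqrt N/4-2)\le1/4$. This is false for large $N$, since $t$ is fixed. ∎

## 5. The closed subgroup theorem

We return to a closed subgroup $G\subset\mathrm{Diff}^l$ with transitive Lie algebra, and build $\Psi$ from a spanning family in $\mathfrak g$.

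### 5.1. Linearization and regularization

**Theorem 5.1** (Closed subgroup theorem). *Let $E\subset C^{l+1}$ be admissible. Then $G^E$ is a closed smooth submanifold of $\mathrm{Diff}^E$, with tangent space $\mathfrak g^E$ at $e$. In particular it is a Banach half-Lie group.*

*More precisely, for $\alpha\in(0,1)$ there is an open ball $U$ around $0$ in the $c^{l,\alpha}$ vector fields, independent of $E$, such that:*

1. *$\Psi$ maps $U\cap\mathfrak X^E$ diffeomorphically onto an open subset of $\mathrm{Diff}^E$;*
2. *for $u\in U\cap\mathfrak X^E$, we have $\Psi(u)\in G$ if and only if $u\in\mathfrak g^E$.*

*The same conclusions hold for every admissible $E\subset c^{l,\alpha}$ which satisfies*

**(N)** *$g^*X\in\bar{\mathfrak g}$ for all $g\in G^E$ and $X\in\mathfrak g$.*

**Corollary 5.2** (Regularization). *Under the hypotheses of Theorem 5.1, let $G^E_0$ be the identity component of $G^E$. Let $H$ be its subgroup of smooth elements, with the $C^\infty$ topology. Then $H$ is dense in $G_0^E$, and the inclusion is a weak homotopy equivalence.*

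**Remark 5.3.** Transitivity cannot be dropped. Take nonzero smooth bumps $f_i$ on the circle, with disjoint supports and tending to $0$ in $C^\infty$. The shears $(x,y)\mapsto(x,y+f_i(x))$ of $\mathbb T^2$ generate a group whose $C^1$ closure is totally disconnected, and not discrete in any admissible class.

Closedness in $\mathrm{Diff}^E$ alone is also insufficient. The following adapts the classical example of integer-valued $L^2$ functions. The maps $(x,y)\mapsto(x+a,y+f(x))$, with $f\in H^3$ and $f'''$ integer-valued, form a closed subgroup of $\mathrm{Diff}^{H^3}(\mathbb T^2)$ containing all translations. It has elements with $f'''\neq0$ arbitrarily near $e$. But $f'''$ is constant along its $C^1$ curves, because $\|h\|_{L^1}\le\|h\|_{L^2}^2$ for integer-valued $h$. So it is not a submanifold.

### 5.2. Proofs of Theorem 5.1 and Corollary 5.2

Put $E_0=c^{l,\alpha}$. We start with the easier inclusion.

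**Lemma 5.4.** *Let $E\subset E_0$ be admissible and $u\in\mathfrak g^E$. Then $\Psi(u)$ belongs to $G$, and is a limit in $E$ of smooth elements of $G$.*

*Proof.* By Proposition 2.6 every $u_j$ lies in $\mathfrak g$. The finite products defining $\Psi(u)$ are thus smooth elements of $G$. They converge in $E$, hence in $C^l$. ∎

For the converse, consider the set
$$\mathcal Z=\{u\in\mathfrak X^{E_0}:\ \Psi(u)\in G,\ \ \Psi(u)^*X_i\in\bar{\mathfrak g}\text{ for all }i\}.$$
Write $d_k(u)$ for the distance from $u$ to $\mathfrak g$ in $C^{k,\alpha}$, and $d_*(u)$ for the uniform distance. These are seminorms, and $d_*(u)=0$ exactly when $u\in\bar{\mathfrak g}$. The next lemma provides compactness in the directions transverse to $\mathfrak g$.

**Lemma 5.5.** *For $u\in\mathcal Z$ near $0$, we have $d_l(u)\le C\,d_*(u)$.*

*Proof.* For $z\in\mathfrak X^{E_0}$ and $y,y_1,\dots,y_\kappa\in\mathfrak g$, identity (1) gives
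$$z-\Big(A_1y-\sum_iK_iy_i\Big)=A_1(z-y)-\sum_iK_i\big([X_i,z]-y_i\big).$$
The field subtracted on the left lies in $\mathfrak g$. Taking infima and using Proposition 2.5, we get
$$d_l(z)\le C_0\Big(d_*(z)+\sum_id_{l-1}([X_i,z])\Big).\tag{12}$$

Let $\Theta_i(u)=\Psi(u)^*X_i$. This is a smooth function of the first jet of $\Psi(u)$. By Theorem 3.2 and (E.4), $\Theta_i$ is smooth from $c^{l,\alpha}$ fields to $c^{l-1,\alpha}$ fields, and $d\Theta_i(0)z=-[X_i,z]$.

We may assume $d_l(u)>0$. Choose $v\in\mathfrak g$ such that $z=u-v$ satisfies $\|z\|_{l,\alpha}\le2d_l(u)$. Then $\|v\|_{l,\alpha}\le3\|u\|_{l,\alpha}$. We have $\Theta_i(u)\in\bar{\mathfrak g}$ by assumption. We also have $\Theta_i(v)\in\bar{\mathfrak g}$, by Lemma 5.4 and Proposition 2.4. By Proposition 2.6(2), $d_{l-1}$ vanishes on both fields. Hence, for $u$ small enough,
$$d_{l-1}([X_i,z])\le\|\Theta_i(u)-\Theta_i(v)-d\Theta_i(0)z\|_{l-1,\alpha}\le\frac{\|z\|_{l,\alpha}}{4\kappa C_0}.$$
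Now (12) gives $d_l(u)\le C_0d_*(u)+\frac12d_l(u)$. ∎

We can now use the rescaling argument of von Neumann and Cartan.

**Lemma 5.6.** *Every $u\in\mathcal Z$ sufficiently near $0$ belongs to $\bar{\mathfrak g}$.*

*Proof.* Otherwise there are $u^\nu\in\mathcal Z$ tending to $0$ in $E_0$, with $\epsilon_\nu=d_*(u^\nu)>0$. By Lemma 5.5 we can write
$$u^\nu=v^\nu+\epsilon_\nu w^\nu,\qquad v^\nu\in\mathfrak g,\quad\|w^\nu\|_{l,\alpha}\le C,\quad d_*(w^\nu)=1 .$$
Then $v^\nu\to0$ in $E_0$. By the Arzelà–Ascoli theorem, a subsequence of $w^\nu$ converges in $C^l$ to a field $w$ with $d_*(w)=1$.

Since $\Psi$ is $C^1$ on $\mathfrak X^{E_0}$ and $d\Psi(0)=\mathrm{Id}$,
$$\frac{\Psi(u^\nu)-\Psi(v^\nu)}{\epsilon_\nu}-w^\nu\longrightarrow0\quad\text{in }E_0 .$$
By Lemma 5.4, $h_\nu=\Psi(u^\nu)\circ\Psi(v^\nu)^{-1}$ belongs to $G$. As $\Psi(v^\nu)^{-1}\to e$ in $C^l$,
$$\frac{h_\nu-\iota}{\epsilon_\nu}=\frac{\Psi(u^\nu)-\Psi(v^\nu)}{\epsilon_\nu}\circ\Psi(v^\nu)^{-1}\longrightarrow w\quad\text{in }C^l.$$
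By the product formula, the flow of $w$ lies in $G$. Proposition 2.6(3) then gives $d_*(w)=0$, a contradiction. ∎

*Proof of Theorem 5.1.* Choose a ball $U\subset\mathfrak X^{E_0}$ on which $\Psi$ is a diffeomorphism and Lemma 5.6 applies. The first point is Proposition 3.6. Under (N), the second follows from Lemmas 5.4 and 5.6. If $E\subset C^{l+1}$, then (N) holds by Proposition 2.6(3).

This gives a submanifold chart at $e$. Right translation by elements of $G^E$ gives one at every point. Finally, $G^E$ is closed because $E\subset C^l$ continuously. ∎

*Proof of Corollary 5.2.* The connected neighborhood $\Psi(U\cap\mathfrak g^E)$ of $e$ generates $G_0^E$. Density therefore follows from Lemma 5.4.

The charts $\Psi(U\cap\mathfrak g^E)\circ h$, with $h\in H$, then cover $G^E_0$. Proposition 3.6, applied to all large $C^k$, shows that in each chart the inclusion of $H$ is the dense linear inclusion $\mathfrak g\to\mathfrak g^E$.

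By a theorem of Palais [25], a continuous linear map with dense image between metrizable locally convex spaces is a homotopy equivalence over every open subset of the target. This applies to all finite intersections of our charts. A map which is a weak equivalence over all finite intersections of members of an open cover is itself a weak equivalence [19, Theorem 6]. ∎

## 6. Automorphism groups and right-invariant metrics

With $l=1$, the first part of Theorem 5.1 covers $C^k$ for $k\ge2$ and $H^s$ for $s>n/2+2$. For automorphism groups we can verify (N) directly and reach the full Sobolev range. In this section $n\ge2$.

### 6.1. Volume-preserving, symplectic and contact groups

**Proposition 6.1.** *Let $G$ be the group of $C^1$ diffeomorphisms preserving each member of a family of smooth tensor fields and smooth subbundles of $TM$. Suppose that $\mathfrak g$ is transitive. Let $E=C^k$ with $k\ge2$, or $E=H^s$ with $s>n/2+1$. Then the conclusions of Theorem 5.1 and Corollary 5.2 hold, and $\mathfrak g^E$ consists of all infinitesimal automorphisms of class $E$.*

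*Proof.* The group $G$ is closed in $\mathrm{Diff}^1$, and $E\subset H^2\cap c^{1,\alpha}$ for some $\alpha$. Let $\mathcal A$ be the Banach algebra $C^0\cap H^1$. Let $\mathfrak a\subset\mathfrak X^{\mathcal A}$ consist of the fields $w$ such that, almost everywhere,
$$\mathcal L_w\tau=0,\qquad[w,Y]\in\xi$$
for each tensor $\tau$ of the family, each subbundle $\xi$ of the family, and each smooth section $Y$ of $\xi$.

The space $\mathfrak a$ is closed and invariant under $\gamma_a^*$, and its smooth elements form $\mathfrak g$. Thus $A_\epsilon\mathfrak a\subset\mathfrak g$, and so $\mathfrak a\subset\bar{\mathfrak g}$. Together with Proposition 2.6(2), this gives $\mathfrak g^E=\mathfrak a\cap\mathfrak X^E$.

To prove (N), it suffices to show that $w=g^*X$ lies in $\mathfrak a$ for $g\in G^E$ and $X\in\mathfrak g$. For any smooth tensor $\sigma$, the map $g\mapsto g^*\sigma$ is continuous from $\mathrm{Diff}^E$ to tensors of class $\mathcal A$. The Lie derivative is a bounded bilinear map from $\mathcal A\times\mathcal A$ to $L^2$. By density of $\mathrm{Diff}^\infty$, the identity
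$$\mathcal L_{g^*X}(g^*\sigma)=g^*(\mathcal L_X\sigma)$$
therefore holds for all $g\in\mathrm{Diff}^E$. Taking $\sigma=\tau$ gives $\mathcal L_w\tau=0$.

For a subbundle $\xi$, choose finitely many smooth sections $Y_p$ and one-forms $\beta^p$ with $Y=\sum\beta^p(Y)Y_p$ on $\xi$. The identity gives $[w,g^*Y_p]\in\xi$. Every smooth section of $\xi$ can be written as $Y=\sum(g^*\beta^p)(Y)\,g^*Y_p$, with coefficients in $\mathcal A$. Leibniz's rule gives $[w,Y]\in\xi$. ∎

No closed range condition is involved. For example, the proposition applies to a linear foliation of a torus, whatever the arithmetic of its slope.

**Theorem 6.2** (Classical groups). *Fix a smooth volume form, symplectic form or contact structure on $M$.*

1. *For an integer $k\ge1$, its $C^k$ automorphisms form a smooth submanifold of $\mathrm{Diff}^k$ if and only if $k\ge2$. For $k=1$ they do not even form a $C^1$ submanifold.*
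2. *Its $H^s$ automorphisms form a smooth Hilbert submanifold of $\mathrm{Diff}^{H^s}$ for every $s>n/2+1$.*

*Proof.* Compactly supported stream functions or Hamiltonians produce infinitesimal automorphisms with any prescribed value at a given point. So $\mathfrak g$ is transitive. Apply Proposition 6.1 and Theorem 4.1. ∎

**Remark 6.3.** The volume and symplectic cases of the second point go back to Ebin and Marsden [12]. In the contact case, [13, §2.3] states the opposite, on the ground that the tangent space is not closed. The space which fails to be closed consists of the contact fields with Hamiltonian in $H^{s+1}$. It is the tangent space of Omori's smaller group, in which the conformal factor is also of class $H^s$. The tangent space of the full group consists of all $H^s$ contact fields, which is closed in $H^s$. Their Hamiltonians $f$ need only satisfy $f\in H^s$ and $df|_\xi\in H^s$, where $\xi$ is the contact distribution.

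### 6.2. An application to strong Sobolev metrics

For an integer $s>n/2+1$, the right-invariant $H^s$ metric is a smooth strong Riemannian metric on $\mathrm{Diff}^{H^s}$ [12]. Bruveris and Vialard [7] proved that the identity component is metrically complete. They also proved that taking flows identifies $L^2([0,1],\mathfrak X^{H^s})$ with the $H^1$ paths starting at $e$. With the submanifold structure available, the usual direct method [3, 7, 27] applies to our subgroups.

**Proposition 6.4** (Hopf–Rinow property). *Let $G$ be as in Proposition 6.1, for instance the contact group, and let $s>n/2+1$ be an integer. With the induced metric, $G_0^{H^s}$ is metrically and geodesically complete, and any two of its points are joined by a minimizing geodesic.*

*Proof.* A Cauchy sequence for the intrinsic distance converges in the ambient group. Its limit lies in the closed submanifold $G_0^{H^s}$, whose intrinsic distance induces its topology. This proves metric completeness, which implies geodesic completeness [17, Chapter VIII].

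Take an energy-minimizing sequence of paths $\varphi^\nu$ in $G_0^{H^s}$ from $e$ to $g$. A subsequence of their Eulerian velocities $u^\nu$ converges weakly in $L^2([0,1],\mathfrak X^{H^s})$ to some $u$, with flow $\varphi$. For each $x$,
$$\begin{aligned}|\varphi^\nu(t,x)-\varphi(t,x)|\le{}& C\int_0^t\|u^\nu(r)\|_1\,|\varphi^\nu(r,x)-\varphi(r,x)|\,dr\\&+\Big|\int_0^t(u^\nu-u)(r,\varphi(r,x))\,dr\Big|.\end{aligned}$$
The last term is bounded and tends to $0$ by weak convergence. Gronwall's lemma gives pointwise convergence of the flows. They are bounded in $C^{1,\delta}$, so they converge in $C^1$ at each time.

Hence $\varphi$ is an $H^1$ path in $G_0^{H^s}$ from $e$ to $g$. By lower semicontinuity it minimizes the energy, so it is a minimizing geodesic. Right invariance gives the result for any two endpoints. ∎

## 7. Conclusion

We proved a closed subgroup theorem for half-Lie groups of diffeomorphisms, assuming a transitive Lie algebra and closedness in a topology one derivative weaker. A single chart linearizes the subgroup in all the stronger classes. This determines the classes $C^k$ in which the volume-preserving, symplectic and contact groups are submanifolds, and it places the full $H^s$ contact group within Hilbert manifold geometry.

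Section 3 uses only the estimates (S.1) and (S.2), so the construction is available whenever a Lie algebra carries smoothing operators satisfying them. Finding such operators on manifolds with boundary is a natural next step. We also leave open whether every component of $G^E$ contains a smooth element.

## Appendix A. Proof of the product formula

The limit $w$ is tangent to $M$, because each $h_\nu$ takes its values in $M$. Using a fixed tubular retraction and a fixed cutoff, extend $(h_\nu-\iota)/\epsilon_\nu$ and $w$ to compactly supported maps $W_\nu$ and $W$ on $\mathbb R^D$. Then $W_\nu\to W$ in $C^l$, and $H_\nu=\mathrm{id}+\epsilon_\nu W_\nu$ restricts to $h_\nu$ on $M$.

Write $y=(y_0,\dots,y_l)$ for the list of derivatives up to order $l$ of a map $f:\mathbb R^D\to\mathbb R^D$ at a point. By the chain rule, the corresponding list for $W\circ f$ is $W^{[l]}(y)$, where $W^{[l]}$ is a continuous vector field on a finite-dimensional space. Composition with $H_\nu$ acts on these lists by
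$$y\longmapsto y+\epsilon_\nu W_\nu^{[l]}(y),$$
and $W_\nu^{[l]}\to W^{[l]}$ uniformly on compact sets.

The system $\dot y=W^{[l]}(y)$ is triangular. Its first equation, $\dot y_0=W(y_0)$, is globally Lipschitz. For $p\ge1$, the equation for $y_p$ is affine in $y_p$, with coefficients continuous in $y_0,\dots,y_{p-1}$. Solutions are therefore unique and global. Those starting at jets of the identity are the jets of the flow of $W$.

Fix a time interval, and a ball containing in its interior all these solutions with base point in $M$. The jets of the iterates of $H_\nu$ define Euler polygons, which we stop when they reach the boundary of the ball. The stopped polygons are uniformly Lipschitz. Along any convergent sequence of base points, every limit solves the system up to the limit of the stopping times. By uniqueness it is one of the solutions above, so no stopping occurs for large $\nu$. The polygons thus converge uniformly in time and in the base point, which is the required convergence in $C^l$. ∎

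## References

[1] G. Allaire and M. Briane. Multiscale convergence and reiterated homogenisation. *Proc. Roy. Soc. Edinburgh Sect. A*, 126, 1996.

[2] A. Avila. On the regularization of conservative maps. *Acta Math.*, 205, 2010.

[3] M. Bauer, P. Harms, and P. W. Michor. Regularity and completeness of half-Lie groups. arXiv:2302.01631.

[4] P. Berger, N. Gourmelon, and M. Helfter. Every diffeomorphism is a total renormalization of a close to identity map. arXiv:2210.09064.

[5] J. Bland and T. Duchamp. The group of contact diffeomorphisms for compact contact manifolds. arXiv:1007.2036.

[6] J.-M. Bony. Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires. *Ann. Sci. École Norm. Sup.*, 14, 1981.

[7] M. Bruveris and F.-X. Vialard. On completeness of groups of diffeomorphisms. *J. Eur. Math. Soc.*, 19, 2017.

[8] D. Burago and B. Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. *Geom. Funct. Anal.*, 8, 1998.

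[9] A. J. Chorin, T. J. R. Hughes, M. F. McCracken, and J. E. Marsden. Product formulas and numerical algorithms. *Comm. Pure Appl. Math.*, 31, 1978.

[10] R. de la Llave and R. Obaya. Regularity of the composition operator in spaces of Hölder functions. *Discrete Contin. Dyn. Syst.*, 5, 1999.

[11] G. de Rham. *Variétés différentiables*. Hermann, 1955.

[12] D. G. Ebin and J. Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. *Ann. of Math.*, 92, 1970.

[13] D. G. Ebin and S. C. Preston. Riemannian geometry of the contactomorphism group. arXiv:1409.2197.

[14] L. Gårding. Note on continuous representations of Lie groups. *Proc. Natl. Acad. Sci. USA*, 33, 1947.

[15] H. Inci, T. Kappeler, and P. Topalov. On the regularity of the composition of diffeomorphisms. *Mem. Amer. Math. Soc.*, 226, 2013.

[16] K. Kazaniecki and M. Wojciechowski. Ornstein's non-inequalities: Riesz product approach. Preprint, 2014.

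[17] S. Lang. *Fundamentals of Differential Geometry*. Springer, 1999.

[18] T. Marquis and K.-H. Neeb. Half-Lie groups. *Transform. Groups*, 23, 2018.

[19] M. C. McCord. Singular homology groups and homotopy groups of finite topological spaces. *Duke Math. J.*, 33, 1966.

[20] C. T. McMullen. Lipschitz maps and nets in Euclidean space. *Geom. Funct. Anal.*, 8, 1998.

[21] K. Modin, A. Nachman, and L. Rondi. A multiscale theory for image registration and nonlinear inverse problems. *Adv. Math.*, 346, 2019.

[22] J. Nash. The imbedding problem for Riemannian manifolds. *Ann. of Math.*, 63, 1956.

[23] K.-H. Neeb. Towards a Lie theory of locally convex groups. *Jpn. J. Math.*, 1, 2006.

[24] H. Omori. *Infinite Dimensional Lie Transformation Groups*. Lecture Notes in Math. 427, Springer, 1974.

[25] R. S. Palais. Homotopy theory of infinite dimensional manifolds. *Topology*, 5, 1966.

[26] M. E. Taylor. *Partial Differential Equations III: Nonlinear Equations*. Springer, second edition, 2011.

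[27] L. Younes. *Shapes and Diffeomorphisms*. Springer, second edition, 2019.

[28] E. Zehnder. Note on smoothing symplectic and volume-preserving diffeomorphisms. In *Geometry and Topology*, Lecture Notes in Math. 597, Springer, 1977.
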